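\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MZ}{\mathsf{M}\Z}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\KGL}{\mathsf{KGL}}
\newcommand{\kgl}{\mathsf{kgl}}
\newcommand{\Hh}{\mathrm{H}}
\newcommand{\KM}{K^{\mathrm{M}}}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\et}{\textup{\'et}}
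\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\fib}{\operatorname{fib}}

\begin{document}
\title{The Motivic Sphere Spectrum and Integral Splittings of the $K$-Theory of Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-exceptional field, for instance one that has positive characteristic or contains $\sqrt{-1}$. We prove that $K_n(F)$ is the direct sum of the motivic cohomology groups $\Hh^{2w-n}(F;\Z(w))$, which answers a question of Kahn. If $F$ has positive characteristic or contains $\bar\Q$, the decomposition can be taken to be a natural isomorphism of rings, so that the Chern character of such a field needs no denominators. For an arbitrary field the same is true once $2$ is inverted. Away from the characteristic, we determine the bigraded algebraic cobordism of a field in the same way. These results come from a splitting of the unit map from the motivic stable stems to motivic cohomology, which we deduce from a calculation with finite coefficients.
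\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a field. Its algebraic $K$-groups are the abutment of the motivic spectral sequence
\begin{equation}\label{eq:ss}
 E_2^{i,j}=\Hh^{i-j}(F;\Z(-j))\Longrightarrow K_{-i-j}(F)
\end{equation}
of \cite{FS,Levine08}. Thus $K_n(F)$ has a finite filtration whose $w$-th layer is a subquotient of $\Hh^{2w-n}(F;\Z(w))$. Adams operations separate the layers, but only after one inverts a set of primes that grows with $n$. They show that the filtration splits over $\Z[1/(n-1)!]$.

More is known with finite coefficients. Call $F$ \emph{exceptional} if it has characteristic $0$ and the image of its $2$-adic cyclotomic character contains $-1$. Fields of positive characteristic are not exceptional, and neither are fields containing $\sqrt{-1}$ or $\sqrt{-2}$. Kahn \cite{Kahn93,Kahn02} decomposed $K_n(F;\Z/\ell^\nu)$ canonically as a sum of Galois cohomology groups, assuming when $\ell=2$ that $\nu\ge2$ and that $F$ is not exceptional. At odd primes this was conditional on the norm residue theorem, which has since been proved. In \cite{Kahn20} he shows that \eqref{eq:ss} degenerates when $F$ contains a separably closed field, and he asks whether his splittings also exist integrally.

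We prove four theorems. The first says that an integral splitting exists for every field to which Kahn's construction applies at all primes.

\begin{restatable}{theorem}{thmSplit}\label{th:split}
Let $F$ be a non-exceptional field. The spectral sequence \eqref{eq:ss} degenerates at $E_2$ and the filtration on its abutment splits. In particular, for all $n\ge0$,
\[ K_n(F)\cong\bigoplus_{w=0}^{n}\Hh^{2w-n}(F;\Z(w)). \]
\end{restatable}

The summand with $w=n$ is the Milnor $K$-group $\KM_n(F)$. The second theorem adds naturality and products, and it covers all fields.

\begin{restatable}{theorem}{thmChern}\label{th:chern}
Consider either of the following situations:
\begin{enumerate}
\item[(a)] $\Lambda=\Z$, and $F$ ranges over the fields that have positive characteristic or contain $\bar\Q$;
\item[(b)] $\Lambda=\Z[1/2]$, and $F$ ranges over all fields.
\end{enumerate}
There is an isomorphism of graded rings
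\[ K_*(F)\otimes\Lambda\cong\bigoplus_{w}\Hh^{2w-*}(F;\Lambda(w)), \]
natural in $F$, whose rationalization is the Chern character.
\end{restatable}

Corollary \ref{cor:sheaves} gives the corresponding integral decomposition of the $K$-theory sheaves on a smooth variety over an algebraically closed field.

\begin{remark}\label{rem:limits}
Some restriction at the prime $2$ is necessary. One has $K_3(\Q)\cong\Z/48$, whereas $\Hh^1(\Q;\Z(2))\cong\Z/24$ and $\KM_3(\Q)\cong\Z/2$; see \cite[Ch.~VI]{Weibel}. We leave two points open. If $F$ has characteristic $0$ and does not contain $\bar\Q$, the splitting of Theorem \ref{th:split} involves choices, and we do not know whether it can be made natural at $2$. We also prove no $2$-primary splitting for exceptional fields.
\end{remark}

\begin{notation}
We write $c$ for the exponential characteristic of $F$. The motivic sphere spectrum, the motivic cohomology spectrum and the algebraic cobordism spectrum are $\one$, $\MZ$ and $\MGL$. The homotopy groups of a motivic spectrum $E$ over $F$ are written $\pi_{s,w}(E;F)$, and
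\[ \Hh_{s,w}(F)=\pi_{s,w}(\MZ;F)=\Hh^{-s}(F;\Z(-w)). \]
The Lazard ring $\LL$ is bigraded by placing $\LL_r$ in bidegree $(2r,r)$.
\end{notation}

The third theorem is the analogue of the first two for algebraic cobordism. Calculations of this kind were made for particular fields, after completion at $2$, in \cite{Ormsby,OO}.

\begin{restatable}{theorem}{thmMGL}\label{th:mgl}
If $F$ is not exceptional, there is an isomorphism of bigraded $\LL$-modules
\[ \pi_{*,*}(\MGL;F)[1/c]\cong\Hh_{*,*}(F)\otimes\LL[1/c]. \]
In either situation of Theorem \ref{th:chern}, the two sides become naturally isomorphic as $\LL$-algebras after tensoring with $\Lambda$.
\end{restatable}

All of this rests on the fourth theorem, which concerns the sphere spectrum. We say that $F$ is \emph{small} if it is finitely generated over a perfect field of finite cohomological dimension.

\begin{restatable}{theorem}{thmSphere}\label{th:sphere}
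Let $F$ be a non-exceptional field, and let
\[ u:\pi_{*,*}(\one;F)[1/c]\to\Hh_{*,*}(F)[1/c] \]
be the unit map.
\begin{enumerate}
\item The map $u$ is surjective and its kernel is a pure subgroup. If $F$ is small, then $u$ is split surjective and its kernel has finite exponent in each bidegree.
\item There is a bigraded additive map $\theta$ in the opposite direction, natural in $F$, such that $u\theta(x)=2x$ and $\theta(x)\theta(x')=2\theta(xx')$.
\end{enumerate}
\end{restatable}

The method comes from a paper of Gant and Williams \cite{GW}. Over an algebraically closed field of characteristic $0$, and for $s\ne0,-1$, they reassemble the group $\pi_{s,w}(\one)$ from its completions and from motivic cohomology. Their point is that the sphere has no rational homotopy beyond motivic cohomology, and that what remains is small enough for completion to see all of it. They note that a similar argument appears in \cite{Hornbostel}.

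This reasoning cannot be applied to $K$-theory directly. A $K$-group mixes several weights, and it may contain torsion elements of infinite height, which finite coefficients do not detect. We therefore move Kahn's construction to the sphere spectrum, where one weight is present at a time. Over a small field the fibre of $\one\to\MZ$ has homotopy groups of finite exponent, away from the characteristic. This takes the place of the finiteness used in \cite{GW}, and it turns statements with finite coefficients into integral ones. We then return to $K$-theory by multiplying by powers of the Bott class.

\begin{remark}
The idea of writing Galois cohomology classes as transfers of symbols times roots of unity, and of lifting them in that form, is Kahn's \cite{Kahn93,Kahn02}; it has antecedents in work of Tate and Soul\'e. The class $\tau$ that we use in place of his Bott element is well known \cite{HKO}, and we construct it as in \cite[\S2.1]{AFH}. Its powers are studied over general fields by Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO}. Bachmann, Burklund and Xu \cite{BBX} describe the completed motivic stable stems of most fields. Our Proposition \ref{pr:modq} is close in spirit to these last two papers, although we use neither.
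\end{remark}

\subsection{Outline}
Section \ref{sec:galois} collects the Galois cohomology that we need. Theorem \ref{th:sphere} is proved in Section \ref{sec:sphere}. In Section \ref{sec:cobordism} we pass from the sphere to algebraic cobordism and to effective $K$-theory, and prove Theorem \ref{th:mgl}. Section \ref{sec:ktheory} deals with the characteristic and proves Theorems \ref{th:split} and \ref{th:chern}. The step from finite to integral coefficients is formal, and it is isolated in Appendix \ref{sec:appendix}.

\subsection{The ground field and other conventions}
The prime field of $F$ is $k$, and $\ell$ is always a prime different from $c$. \emph{In the rest of this subsection and in Sections \ref{sec:galois}--\ref{sec:cobordism}, the integer $c$ is inverted in every spectrum and every abelian group, and we omit this from the notation.}

Motivic spectra are defined over $k$ unless we say otherwise. For fixed $w$, the groups $\pi_{s,w}(E;F)$ are the homotopy groups of a classical spectrum $E_w(F)$, which is functorial in $F$ and exact in $E$. They commute with filtered unions of fields \cite[App.~A]{Hoyois15}, a property we call continuity. We extend them to finite products of fields in the evident way. We use the sign convention for which $\Hh_{*,*}(F)$ is the usual motivic cohomology ring \cite{DDIO}. Classes of stems $s$ and $s'$ then commute up to $(-1)^{ss'}$ and a power of $\langle-1\rangle$. The following facts are used freely.

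\smallskip\noindent\emph{The norm residue theorem} \cite{Voevodsky,HW}. Let $w\ge0$. The map $\Hh^j(F;\Z(w))\to\Hh^j_\et(F;\Z(w))$ is bijective for $j\le w+1$. Its source is $\KM_w(F)$ for $j=w$ and is $0$ for $j>w$. The group $\Hh^j(F;\Z/\ell^\nu(w))$ is $\Hh^j_\et(F;\mu_{\ell^\nu}^{\otimes w})$ for $j\le w$ and is $0$ for $j>w$.

\smallskip\noindent\emph{Morel's theorem} \cite{Morel}. One has $\pi_{-j,-j}(\one;F)=\KMW_j(F)$, and in these bidegrees $u$ is reduction modulo $\eta$. The element $h=1+\langle-1\rangle$ satisfies $h\eta=0$, $\langle-1\rangle h=h$ and $u(h)=2$. Hence $ha\in\KMW_j(F)$ is well defined for $a\in\KM_j(F)$, and $(ha)(ha')=2h\,aa'$.

\smallskip\noindent\emph{Transfers} (see \cite{Hoyois14}). A finite \'etale $F$-algebra $R$ gives maps $\Tr_{R/F}:\pi_{s,w}(E;R)\to\pi_{s,w}(E;F)$. They are natural in $E$, transitive, and compatible with base change, and they satisfy the projection formula. For motivic cohomology they are the usual transfers, so they correspond to corestriction in Galois cohomology.

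\section{Cyclotomic twists in Galois cohomology}\label{sec:galois}

The arguments in this section are variants of those in \cite{Kahn93,Kahn02,Kahn20}. We give them in the form that we shall use.

\subsection{Generators and relations}\label{sec:generators}
Let $\kappa$ be the $\ell$-adic cyclotomic character. It identifies $\Gamma=\Gal(F(\mu_{\ell^\infty})/F)$ with a closed subgroup of $\Z_\ell^\times$. Suppose that $F$ is not exceptional. Then $\Gamma$ is procyclic: this is automatic for odd $\ell$, and for $\ell=2$ the group $\Gamma$ embeds in $\Z_2^\times/\{\pm1\}\cong\Z_2$.

Every extension of $F$ is again non-exceptional. In characteristic $0$, being non-exceptional means containing a non-real element of $\Q(\mu_{2^\infty})$. It follows that $F$ is a filtered union of finitely generated non-exceptional fields.

Suppose further that $F$ is finitely generated. The algebraic closure $L$ of $k$ in $F$ is then a finite field or a totally imaginary number field, so it has cohomological dimension at most $2$. In particular $F$ is small. The fields $L$ and $F$ have the same group $\Gamma$, which is open in $\Z_\ell^\times$. The topological generators of $\Gamma$ form an open set, so we may choose one, $\gamma$, for which $\kappa(\gamma)$ is an integer $v>1$.

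Fix $j\ge0$. If $P$ is the permutation Galois module attached to a finite separable extension $F'/F$, then Shapiro's lemma and the norm residue theorem give
\begin{equation}\label{eq:perm}
 \Hh^j_\et(F;P\otimes\Z(j))=\KM_j(F'),\qquad \Hh^{j+1}_\et(F;P\otimes\Z(j))=0 .
\end{equation}
We also have $\mu_q^{\otimes m}\otimes^{\mathbf L}\Z(j)\simeq\mu_q^{\otimes(j+m)}$ on the \'etale site when $q$ is a power of $\ell$.

\begin{lemma}\label{lem:generation}
Let $F$ be non-exceptional, let $q$ be a power of $\ell$, and let $j,m\ge0$. The group $\Hh^j(F;\Z/q(j+m))$ is generated by the classes $\Tr_{F'/F}(az)$, where $F'/F$ is finite and separable, $a\in\KM_j(F')$, and $z\in\Hh^0(F';\Z/q(m))$.
\end{lemma}
\begin{proof}
The Galois group acts on $M=\mu_q^{\otimes m}$ through a finite cyclic group $G$. Let $P$ be the sum of one copy of $\Z[G/G']$ for each subgroup $G'\subseteq G$ and each $z\in M^{G'}$. Let $P\to M$ send the generator of that copy to $z$, and let $Q$ be the kernel. The map $P\to M$ is surjective on $G'$-invariants and $\Hh^1(G';P)=0$, so $\Hh^1(G';Q)=0$ for every $G'$. By the theorem of Endo and Miyata (\cite{EM}, \cite[Prop.~2]{CTS}), a lattice over a cyclic group with this property is a direct summand of a permutation lattice. Hence $\Hh^{j+1}_\et(F;Q\otimes\Z(j))=0$ by \eqref{eq:perm}. The map
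\[ \Hh^j_\et(F;P\otimes\Z(j))\to\Hh^j_\et(F;\mu_q^{\otimes(j+m)}) \]
is therefore surjective. On the summand indexed by $(G',z)$ it is $a\mapsto\Tr_{F'/F}(az)$, where $F'$ is the fixed field of $G'$.
\end{proof}

\begin{lemma}\label{lem:relations}
Let $F$ be finitely generated and non-exceptional, with $\gamma$ and $v$ as above. Let $m,\lambda\ge1$, and put $F_\lambda=F(\mu_{\ell^\lambda})$ and $d=[F_\lambda:F]$. Let $e$ be the $\ell$-adic valuation of $v^{md}-1$. Then $e\ge\lambda$, any generator $z$ of $\mu_{\ell^e}^{\otimes m}$ is defined over $F_\lambda$, and the sequence
\[ \KM_j(F_\lambda)_{(\ell)}\xrightarrow{\ \gamma^{-1}-v^m\ }\KM_j(F_\lambda)_{(\ell)}\xrightarrow{\ a\mapsto\Tr(az)\ }\Hh^j(F;\Z/\ell^e(j+m))\to0 \]
is exact.
\end{lemma}
\begin{proof}
The element $\gamma^d$ topologically generates $\Gal(F(\mu_{\ell^\infty})/F_\lambda)$, and this gives the first two claims. With $G=\Gal(F_\lambda/F)$, there is an exact sequence of Galois modules
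\[ 0\to\Z_{(\ell)}[G]\xrightarrow{\ \gamma-v^m\ }\Z_{(\ell)}[G]\xrightarrow{\ 1\mapsto z\ }\mu_{\ell^e}^{\otimes m}\to0 . \]
Tensor it with $\Z(j)$ and apply \eqref{eq:perm}. Under Shapiro's isomorphism, multiplication by $\gamma$ on the group ring becomes the action of $\gamma^{-1}$ on $\KM_j(F_\lambda)$.
\end{proof}

\subsection{Algebraically closed constants}

The next statement is \cite[Thm.~A.3.1]{Kahn20}, combined with continuity.

\begin{proposition}[Kahn]\label{pr:divisible}
If $F$ contains an algebraic closure $\bar k$ of $k$, then $\Hh^j(F;\Z(w))$ is divisible for $j<w$.
\end{proposition}

\begin{lemma}\label{lem:descent}
Let $F$ be finitely generated of positive characteristic. Let $F^\circ$ be a compositum of $F$ and $\bar k$, and put $G=\Gal(F^\circ/F)\cong\hat\Z$. Then $\Hh_{*,*}(F)\to\Hh_{*,*}(F^\circ)^G$ is an isomorphism.
\end{lemma}
\begin{proof}
Only the groups $\Hh^j(-;\Z(w))$ with $j\le w$ can be nonzero, and these may be computed in the \'etale topology. By the Hochschild--Serre spectral sequence, it is enough to show that $D=\Hh^b(F^\circ;\Z(w))$ has no higher $G$-cohomology when $b<w$.

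The group $D$ is divisible and $G$ has cohomological dimension $1$. Hence $\Hh^i(G;D)=0$ for $i\ge2$, and $\Hh^1(G;D)$ is a quotient of $\Hh^1(G;D_{\mathrm{tors}})$. The latter is the cokernel of $\phi-1$ on $D_{\mathrm{tors}}$, where $\phi$ is the Frobenius generator of $G$. The $\ell$-primary part of $D_{\mathrm{tors}}$ is a quotient of
\[ \Hh^{b-1}(F^\circ;\Q_\ell/\Z_\ell(w))=\KM_{b-1}(F^\circ)\otimes\Q_\ell/\Z_\ell(m),\qquad m=w-b+1>0. \]
We finish with an argument of Tate. Any $a\in\KM_{b-1}(F^\circ)$ is fixed by some $\phi^d$, and $\phi^d-1$ is surjective on $\Q_\ell/\Z_\ell(m)$. So every $a\otimes z$ is in the image of $\phi^d-1$, and therefore in the image of $\phi-1$.
\end{proof}

\section{The sphere spectrum over \texorpdfstring{$F$}{F}}\label{sec:sphere}

\subsection{The fibre of the unit map}
We write $f_rE$ and $s_rE$ for the effective covers and the slices of $E$. We write $\Fil^r$ for the image of $\pi_{s,w}(f_rE;F)$ in $\pi_{s,w}(E;F)$. Two results on the slices of the sphere will be needed.
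\begin{enumerate}
\item[(S1)] The unit identifies $s_0\one$ with $\MZ$, so its fibre is $f_1\one$. One has $s_1\one\simeq\Sigma^{1,1}\MZ/2$. For every $r\ge1$, the slice $s_r\one$ is a finite sum of spectra $\Sigma^{t,r}\MZ/n$ with $t\ge r$ and $n\ge1$. See \cite{Levine08}, \cite[\S8]{Levine14} and \cite[Thm.~2.12]{RSO}.
\item[(S2)] If $E$ is a finite motivic spectrum and $F$ is small, then for all $r,s,w$ the map $\pi_{s,w}(f_NE;F)\to\pi_{s,w}(f_rE;F)$ vanishes for large $N$. This is Levine's convergence theorem \cite{Levine13}.
\end{enumerate}

\begin{lemma}\label{lem:bounded}
For any field $F$ and any $N\ge1$, the subquotient $\Fil^1/\Fil^N$ of $\pi_{s,w}(\one;F)$ has finite exponent. If $F$ is small, then $\pi_{s,w}(f_1\one;F)$ has finite exponent.
\end{lemma}
\begin{proof}
Each of these groups has a finite filtration whose layers are subquotients of groups $\pi_{s,w}(s_r\one;F)$ with $r\ge1$. For the second group this uses (S2). Now apply (S1).
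\end{proof}

\subsection{Finite coefficients}
Fix $\ell$, and put $k_\lambda=k(\mu_{\ell^\lambda})$ and $k_\infty=k(\mu_{\ell^\infty})$.

\begin{lemma}\label{lem:tau}
The $\ell$-completion of the sphere spectrum over $k_\infty$ has a homotopy class $\tau$ of bidegree $(0,-1)$ with the following properties. For $m\ge0$, let $\tau^m_\nu\in\pi_{0,-m}(\one/\ell^\nu;k_\infty)$ be the reduction of $\tau^m$.
\begin{enumerate}
\item The class $z^m_\nu=u(\tau^m_\nu)$ generates $\Hh^0(k_\infty;\Z/\ell^\nu(m))=\mu_{\ell^\nu}^{\otimes m}$.
\item One has $\ell^\nu\tau^m_\nu=0$, and $g\tau^m_\nu=\kappa(g)^m\tau^m_\nu$ for all $g\in\Gal(k_\infty/k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work over $k_\infty$. Let $X$ be the $\ell$-localization of $\Sigma^\infty\Gm=\Sigma^{1,1}\one$, and let $e_n$ be the self-map of $X$ induced by the $n$-th power map of $\Gm$. It is multiplication by $\sum_{i=0}^{n-1}\langle(-1)^i\rangle$; see \cite[\S2.1]{AFH}. If $\ell=2$, then $-1$ is a square in $k_\infty$. If $\ell$ is odd, then $\langle-1\rangle-1$ is killed by a power of $2$, because $k_\infty$ is not formally real. In both cases $e_n$ is homotopic to $n$.

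Form the tower $\cdots\xrightarrow{e_\ell}X\xrightarrow{e_\ell}X$. Let $\tilde X$ be its limit, and put
\[ W=\fib(\tilde X\to X)=\lim_\nu\,\fib(e_{\ell^\nu}). \]
The spectrum $W$ is $\ell$-complete and $\ell$ acts invertibly on $\tilde X$. Hence the boundary map $X\to\Sigma W$ is the $\ell$-completion of $X$.

Choose primitive $\ell^\nu$-th roots of unity $\zeta_\nu$ with $\zeta_{\nu+1}^\ell=\zeta_\nu$. They give strictly compatible pointed maps from $S^0$ to the terms of the tower of copies of $\Gm$, and the map to the last term is constant because $\zeta_0=1$. We obtain a map $\one\to W$, that is, a class $\tau_\zeta\in\pi_{1,0}(X^\wedge_\ell)=\pi_{0,-1}(\one^\wedge_\ell)$. Put $\tau=\tau_\zeta$. By construction, the Bockstein of its image in $\Hh^0(k_\infty;\Z/\ell(1))$ is $\zeta_1^{\pm1}$. This image is therefore nonzero, and (1) follows.

Let $n$ be a positive integer prime to $\ell$. The $n$-th power map acts on the whole tower and takes $\zeta$ to $\zeta^n$. The induced self-map of $\Sigma W=X^\wedge_\ell$ extends $e_n\simeq n$, so it is multiplication by $n$, by the universal property of completion. Thus $\tau_{\zeta^n}=n\tau_\zeta$. By transport of structure $g\tau_\zeta=\tau_{g\zeta}$. This proves the second formula of (2) whenever $\kappa(g)$ is a positive integer. Such $g$ are dense, since $\kappa$ has open image.

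The first formula of (2) holds because $\tau^m_\nu$ is a reduction modulo $\ell^\nu$. By that formula and continuity, both sides of the second formula are locally constant in $g$. It therefore holds for all $g$.
\end{proof}

The class $z^m_\nu$ is defined over any field whose Galois group acts trivially on $\mu_{\ell^\nu}^{\otimes m}$. The same is not automatic for $\tau^m_\nu$, since the sphere spectrum does not satisfy Galois descent. This is the issue in the next proof.

\begin{proposition}\label{pr:modq}
Let $F$ be non-exceptional and let $q=\ell^\nu$. Then $u:\pi_{s,w}(\one/q;F)\to\pi_{s,w}(\MZ/q;F)$ is surjective for all $s$ and $w$.
\end{proposition}
\begin{proof}
By continuity we may take $F$ finitely generated. The target is either $0$ or of the form $\Hh^j(F;\Z/q(j+m))$ with $j,m\ge0$. The map $u$ commutes with transfers, and Milnor symbols lift to the sphere. By Lemma \ref{lem:generation}, it is therefore enough to lift a class $z\in\Hh^0(F';\Z/q(m))$, where $F'$ is finitely generated and non-exceptional.

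Such a class is defined over the algebraic closure $L$ of $k$ in $F'$. If it has order $\ell^{\nu'}$, it is the image of a multiple of $z^m_{\nu'}$ under the map induced by a map of Moore spectra $\one/\ell^{\nu'}\to\one/\ell^\nu$. We may thus assume that the Galois group of $L$ acts trivially on $\mu_q^{\otimes m}$ and that $z=z^m_\nu$. The case $m=0$ is clear, so let $m\ge1$.

The obstruction to lifting $z$ is its boundary $\partial z\in\pi_{-1,-m}(f_1\one/q;L)$. The motivic cohomology of $L$ with finite coefficients vanishes in degrees at least $3$. By (S1), this gives $\pi_{-1,-m}(s_r\one/q;L)=0$ for $r\ge2$. By (S2), $\pi_{-1,-m}(f_2\one/q;L)=0$. It is therefore enough to show that the image $o$ of $\partial z$ in $\pi_{-1,-m}(s_1\one/q;L)$ vanishes. For odd $\ell$ this group is $0$.

Let $\ell=2$. Then $s_1\one/q\simeq\Sigma^{1,1}\MZ/2\vee\Sigma^{2,1}\MZ/2$, and the group containing $o$ is $\Hh^2(L;\Z/2(m+1))$. Put $L_\infty=L(\mu_{2^\infty})$, and let $\gamma$ be a topological generator of $\Gal(L_\infty/L)\cong\Z_2$. For a motivic spectrum $E$, define
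\[ E^\gamma=\fib\bigl(\gamma-1:E_{-m}(L_\infty)\to E_{-m}(L_\infty)\bigr). \]
Restriction lifts to a natural map $\rho:E_{-m}(L)\to E^\gamma$ of exact functors of $E$.

We claim first that $\rho(o)=0$. Since $\kappa(\gamma)^m\equiv1\pmod q$, Lemma \ref{lem:tau} shows that $\gamma$ fixes $\tau^m_\nu$. So $\tau^m_\nu$ lifts to a class $y\in\pi_0((\one/q)^\gamma)$. The group $\pi_0((\MZ/q)^\gamma)$ injects into $\Hh^0(L_\infty;\Z/q(m))$, because $\Hh^{-1}(L_\infty;\Z/q(m))=0$. Hence $u(y)=\rho(z)$. It follows that $\rho(\partial z)=\partial u(y)=0$, which proves the claim.

We claim next that $\rho$ is injective on $\Hh^2(L;\Z/2(m+1))$. The continuous cohomology of $\Z_2$ with coefficients in a discrete $2$-primary torsion module consists of the kernel and cokernel of $\gamma-1$. Therefore the analogue of $\rho$ for \'etale cohomology with coefficients in $\Z/2$ is an equivalence. The map $\Hh^2(L;\Z/2(m+1))\to\Hh^2_\et(L;\Z/2)$ is injective and is compatible with $\rho$. This proves the second claim, and so $o=0$.
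\end{proof}

\subsection{Canonical lifts}
By continuity, each $\tau^m_\nu$ comes from some $k_\lambda$. We fix such a preimage and give the same name to its images over larger fields. Any finite list of identities that holds over $k_\infty$ holds over $k_\lambda$ for all large $\lambda$. For given $m$ and $\nu$, this applies to Lemma \ref{lem:tau}(2).

\begin{definition}
Let $x\in\Hh^j(F;\Z(j+m))$ with $m\ge1$. A \emph{presentation of $x$ of level $\lambda$} consists of a finite \'etale $F$-algebra $R$, a homomorphism $k_\lambda\to R$, and an element $a\in\KM_j(R)$ such that
\[ \Tr_{R/F}(a\,z^m_\lambda)=x \quad\text{in }\Hh^j(F;\Z/\ell^\lambda(j+m)). \]
For $\lambda$ large compared with $\nu$, the \emph{value} of the presentation modulo $\ell^\nu$ is
\[ \Tr_{R/F}(ha\,\tau^m_\nu)\in\pi_{-j,-j-m}(\one/\ell^\nu;F). \]
We allow $j<0$, in which case $a=0$ and the value is $0$.
\end{definition}

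Suppose $R$ is a field. Two homomorphisms $k_\lambda\to R$ differ by an element of $\Gal(k_\lambda/k)$. By Lemma \ref{lem:tau}(2), exchanging one for the other multiplies $z^m_\lambda$ and $\tau^m_\nu$ by the same integer, which can be absorbed into $a$. So \emph{on each factor of $R$ the homomorphism from $k_\lambda$ may be chosen at will}, without changing the value.

\begin{lemma}\label{lem:value}
Let $F$ be finitely generated and non-exceptional. Then $x$ has presentations of every level. For given $\nu$, all presentations of $x$ of sufficiently high level have the same value modulo $\ell^\nu$.
\end{lemma}
\begin{proof}
We may assume $j\ge0$. The first statement follows from the surjectivity in Lemma \ref{lem:relations}, since $e\ge\lambda$ there.

Choose $\lambda_0\ge\nu$ such that $\tau^m_\nu$ is defined over $k_{\lambda_0}$ and satisfies Lemma \ref{lem:tau}(2) there. Let $e$ be the integer that Lemma \ref{lem:relations} attaches to $\lambda_0$. For $b\in\KM_j(F_{\lambda_0})$, put $t(b)=\Tr_{F_{\lambda_0}/F}(hb\,\tau^m_\nu)$. The transfer is Galois invariant, so
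\[ t(\gamma^{-1}b)=\Tr_{F_{\lambda_0}/F}(hb\cdot\gamma\tau^m_\nu)=v^m\,t(b). \]
By Lemma \ref{lem:relations}, there is a homomorphism $\bar t$ on $\Hh^j(F;\Z/\ell^e(j+m))$ such that $t(b)=\bar t(\Tr(b\,z^m_e))$.

Now let $(R,a)$ be a presentation of level $\lambda\ge e$. Choose an $F$-algebra map $F_\lambda\to R$. We may assume that the given map $k_\lambda\to R$ factors through it. Put $b=\Tr_{R/F_{\lambda_0}}(a)$. By the projection formula, the value of the presentation is $t(b)$, and $\Tr(b\,z^m_e)$ is the reduction of $x$ modulo $\ell^e$. So the value is $\bar t(x \bmod \ell^e)$, which depends only on $x$.
\end{proof}

\subsection{Integral coefficients}
We can now prove the theorem on the sphere spectrum.

\thmSphere*
\begin{proof}
Suppose first that $F$ is small. By Lemma \ref{lem:bounded} and Proposition \ref{pr:modq}, the fibre sequence
\[ (f_1\one)_w(F)\to\one_w(F)\to\MZ_w(F) \]
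satisfies the hypotheses of Proposition \ref{pr:fracture}. This proves (1) for small fields. A filtered colimit of split short exact sequences is pure exact, so (1) follows in general.

By continuity, it is enough to prove (2) for finitely generated $F$. Let $x\in\Hh^j(F;\Z(j+m))$. If $m=0$, put $\theta(x)=hx$. If $m\ge1$, let $\theta_{\ell^\nu}(x)$ be the common value given by Lemma \ref{lem:value}. These classes are compatible as $\nu$ varies, and $u\theta_{\ell^\nu}(x)$ is the reduction of $2x$. By Proposition \ref{pr:fracture}(2), there is a unique class $\theta(x)$ that satisfies $u\theta(x)=2x$ and reduces to $\theta_{\ell^\nu}(x)$ for all $\ell$ and $\nu$.

The identities that remain to be proved all hold after applying $u$. By the same proposition, we may check them modulo $\ell^\nu$ for each $\ell$ and each $\nu\ge2$. Let $(R,a)$ and $(R',a')$ be presentations of $x$ and $x'$ of the same high level. If $x$ and $x'$ have the same bidegree, then $(R\times R',(a,a'))$ is a presentation of $x+x'$, so $\theta$ is additive. The base change of a presentation is a presentation, so $\theta$ is natural.

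It remains to treat products. Let $x'\in\Hh^{j'}(F;\Z(j'+m'))$. If $m=m'=0$, the formula is $(hx)(hx')=2h\,xx'$. If $m=0<m'$, then $(R',xa')$ is a presentation of $xx'$, and the formula follows from the projection formula. The case $m'=0<m$ is symmetric.

Let $m,m'\ge1$. Since $\nu\ge2$, the Moore spectrum $\one/\ell^\nu$ is annihilated by $\ell^\nu$. So the map $\one\wedge\one/\ell^\nu\to\one/\ell^\nu\wedge\one/\ell^\nu$ has a retraction $\mu$. If $y$ and $y'$ are homotopy classes of $\one$ or of $\one^\wedge_\ell$, then $\mu$ takes their reductions to the reduction of $yy'$. In particular $\mu(\tau^m_\nu,\tau^{m'}_\nu)=\tau^{m+m'}_\nu$ over $k_\infty$, and so over $k_\lambda$ for large $\lambda$.

Put $R''=R\otimes_FR'$. We give it the map from $k_\lambda$ that comes from $R$. On each factor of $R''$ we multiply $a'$ by the integer that compensates for this choice, and we call the result $a''$. Base change and the projection formula give
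\begin{align*}
 \Tr_{R/F}(a\,z^m_\lambda)\cdot\Tr_{R'/F}(a'z^{m'}_\lambda)&=\Tr_{R''/F}(aa''\,z^{m+m'}_\lambda),\\
 \mu\bigl(\Tr_{R/F}(ha\,\tau^m_\nu),\Tr_{R'/F}(ha'\tau^{m'}_\nu)\bigr)&=2\Tr_{R''/F}(h\,aa''\,\tau^{m+m'}_\nu).
\end{align*}
No signs occur, because $\tau^m_\nu$ has stem $0$ and $\langle-1\rangle h=h$. The first line says that $(R'',aa'')$ is a presentation of $xx'$. The second then says that $\theta(x)\theta(x')$ and $2\theta(xx')$ have the same reduction modulo $\ell^\nu$.
\end{proof}

\begin{remark}
Let $F$ be algebraically closed of characteristic $0$. Gant and Williams show that $\pi_{-1,w}(\one;F)$ is divisible, and they conjecture that $u$ is an isomorphism on it \cite[\S3.1]{GW}. This follows from Theorem \ref{th:sphere}(1), since a divisible group has no nonzero summand of finite exponent.
\end{remark}

\section{Algebraic cobordism and effective \texorpdfstring{$K$}{K}-theory}\label{sec:cobordism}

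Let $\KGL$ be the algebraic $K$-theory spectrum, let $\kgl=f_0\KGL$, and let $\beta$ be the Bott class, of bidegree $(2,1)$. In this section $(E,A)$ is either $(\MGL,\LL)$ or $(\kgl,\Z[\beta])$, and $A_r$ is the part of $A$ in bidegree $(2r,r)$. The ring spectrum $E$ is effective, and each $\alpha\in A_r$ gives a map $\Sigma^{2r,r}\one\to f_rE$. The following facts are proved in \cite{Levine08}, \cite{Spitzweck} and \cite[\S8]{Hoyois15}.
\begin{enumerate}
\item[(E1)] These maps induce an equivalence $\Sigma^{2r,r}\MZ\otimes A_r\simeq s_rE$.
\item[(E2)] One has $\pi_{s,w}(f_rE;F)=0$ for $r>s-w$.
\end{enumerate}

Let $B_{s,w}(F)$ be the image of $\ker(u)$ under $\pi_{s,w}(\one;F)\to\pi_{s,w}(E;F)$.

\begin{lemma}\label{lem:error}
The map $\pi_{s,w}(\one;F)\to\pi_{s,w}(E;F)$ vanishes on $\Fil^N$ for $N>s-w$. The group $B_{s,w}(F)$ has finite exponent, and it is $0$ when $s=w$.
\end{lemma}
\begin{proof}
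The map $f_N\one\to E$ factors through $f_NE$, so the first statement follows from (E2). Since $\ker(u)=\Fil^1$, the second follows from the first and Lemma \ref{lem:bounded}.
\end{proof}

\begin{definition}
Let $\Lambda$ be $\Z$ or $\Z[1/2]$. A bigraded additive map
\[ \sigma:\Hh_{*,*}(F)\otimes\Lambda\to\pi_{*,*}(E;F)\otimes\Lambda \]
is \emph{spherical} if each $\sigma(x)$ is the image of some $y\in\pi_{*,*}(\one;F)\otimes\Lambda$ with $u(y)=x$.
\end{definition}

\begin{proposition}\label{pr:Phi}
If $\sigma$ is spherical, then the slice spectral sequence of $E\otimes\Lambda$ over $F$ degenerates, and
\[ \Phi:\Hh_{*,*}(F)\otimes A\otimes\Lambda\to\pi_{*,*}(E;F)\otimes\Lambda,\qquad x\otimes\alpha\mapsto\sigma(x)\alpha, \]
is an isomorphism that splits the slice filtration.
\end{proposition}
\begin{proof}
We omit $\Lambda$. Let $y$ be a lift of $x$ as in the definition, and let $\alpha\in A_r$. By (E1), the class $y\alpha\in\pi_{*,*}(f_rE;F)$ maps to $x\otimes\alpha$ in $\pi_{*,*}(s_rE;F)$. So $f_rE\to s_rE$ is surjective on all homotopy groups over $F$, and $f_{r+1}E\to f_rE$ is injective on them. The spectral sequence therefore degenerates, and $\Fil^r/\Fil^{r+1}=\Hh_{*,*}(F)\otimes A_r$. The map $\Phi$ sends $\Hh_{*,*}(F)\otimes A_r$ into $\Fil^r$ and induces the identity on each layer. By (E2), the filtration is finite in each bidegree.
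\end{proof}

If $\sigma$ is a ring homomorphism, then $\Phi$ is an isomorphism of $A$-algebras.

\begin{proposition}\label{pr:sections}
\leavevmode
\begin{enumerate}
\item If $F$ is not exceptional, there is a spherical map with $\Lambda=\Z$.
\item For fields of characteristic $0$, there is a natural spherical ring homomorphism with $\Lambda=\Z[1/2]$.
\item For fields containing $\bar k$, the spherical map with $\Lambda=\Z$ is unique, natural and multiplicative.
\item For fields of positive characteristic, there is a natural isomorphism of $A$-algebras $\Phi:\Hh_{*,*}(F)\otimes A\to\pi_{*,*}(E;F)$ that splits the slice filtration. Restriction to a compositum of $F$ and $\bar k$ is injective on both sides, and over that compositum $\Phi$ is the isomorphism given by \textup{(3)}.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Fix $(s,w)$ and an integer $N>\max\{0,s-w\}$. By Theorem \ref{th:sphere}(1), the sequence
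\[ 0\to\Fil^1/\Fil^N\to\pi_{s,w}(\one;F)/\Fil^N\to\Hh_{s,w}(F)\to0 \]
is a pushout of a pure exact sequence, so it is pure exact. It splits by Lemmas \ref{lem:bounded} and \ref{lem:pure}. Compose a section with the map to $\pi_{s,w}(E;F)$ provided by Lemma \ref{lem:error}.

(2) The algebra $R=F\otimes_\Q\Q(\sqrt{-1})$ is a product of non-exceptional fields. Let $\sigma(x)$ be the image of $\frac14\Tr_{R/F}\theta(x_R)$. This is natural and spherical. Since $\theta$ commutes with the involution of $R$ over $F$, the restriction of $\sigma(x)$ to $R$ is the image of $\frac12\theta(x_R)$. By Theorem \ref{th:sphere}(2), this restriction is multiplicative in $x$.

Since $B_{0,0}(F)=0$, we have $\sigma(1)=1$, and $\Tr_{R/F}(1)=2$ in $\pi_{0,0}(E;F)$. The latter shows that restriction to $R$ is injective on $\pi_{*,*}(E;F)[1/2]$. Hence $\sigma$ is a ring homomorphism.

(3) The group $\Hh_{s,w}(F)$ vanishes for $s<w$, and by Proposition \ref{pr:divisible} it is divisible for $s>w$. By Lemma \ref{lem:error}, for every field $F'$ over $k$,
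\begin{equation}\label{eq:rigid}
 \operatorname{Hom}\bigl(\Hh_{s,w}(F),B_{s',w'}(F')\bigr)=0\qquad\text{if $s\ne w$ or $s'=w'$.}
\end{equation}
The difference of two spherical maps is a homomorphism $\Hh_{s,w}(F)\to B_{s,w}(F)$. The failure of naturality along $F\to F'$ is a homomorphism $\Hh_{s,w}(F)\to B_{s,w}(F')$. Both vanish by \eqref{eq:rigid}.

The expression $\sigma(x)\sigma(x')-\sigma(xx')$ is biadditive and takes values in $B_{*,*}(F)$. If either variable has a bidegree with $s\ne w$, we apply \eqref{eq:rigid} in that variable. Otherwise the product has a bidegree with $s'=w'$, and \eqref{eq:rigid} applies again.

(4) By continuity we may assume that $F$ is finitely generated. Let $F^\circ$ and $G$ be as in Lemma \ref{lem:descent}. By (3), the isomorphism $\Phi$ over $F^\circ$ is $G$-equivariant. So the slice filtration induces a filtration on $\pi_{*,*}(E;F^\circ)^G$ with layers $\Hh_{*,*}(F^\circ)^G\otimes A_r$. By (1) and Proposition \ref{pr:Phi}, the layers of $\pi_{*,*}(E;F)$ are $\Hh_{*,*}(F)\otimes A_r$. Lemma \ref{lem:descent} now shows that
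\[ \pi_{*,*}(E;F)\to\pi_{*,*}(E;F^\circ)^G \]
is a filtered isomorphism. We define $\Phi$ over $F$ by taking $G$-invariants. It is natural because every homomorphism of fields extends to their composita with $\bar k$.
\end{proof}

\thmMGL*
\begin{proof}
Take $E=\MGL$ in Propositions \ref{pr:Phi} and \ref{pr:sections}. Part (1) of the latter gives the first statement. Parts (3) and (4) cover situation (a), and parts (2) and (4) cover situation (b).
\end{proof}

\section{Application to the \texorpdfstring{$K$}{K}-groups of a field}\label{sec:ktheory}

From here on, $c$ is inverted only where indicated. The spectral sequence \eqref{eq:ss} is the weight $0$ part of the slice spectral sequence of $\kgl$ \cite{Levine08}, and $K_n(F)=\pi_{n,0}(\kgl;F)$. Each part of Proposition \ref{pr:sections} therefore gives an isomorphism
\begin{equation}\label{eq:PhiK}
 \Phi:\bigoplus_{w=0}^n\Hh^{2w-n}(F;\Lambda(w))[1/c]\to K_n(F)\otimes\Lambda[1/c]
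\end{equation}
that splits the filtration.

The Chern character and the Adams operations $\psi^g$ are induced by maps of motivic spectra $\KGL\to\bigvee_w\Sigma^{2w,w}\mathsf M\Q$ and $\KGL\to\KGL[1/g]$; see \cite[\S\S5--6]{Riou}. The first takes $\beta^w$ to the unit of the $w$-th summand, and the second takes it to $g^w\beta^w$. Maps of spectra are linear over the homotopy groups of the sphere. So for $x\in\Hh^{2w-n}(F;\Lambda(w))[1/c]$ we have
\begin{equation}\label{eq:eigen}
 \operatorname{ch}\Phi(x)=x\ \text{ rationally},\qquad \psi^g\Phi(x)=g^w\Phi(x)\ \text{ after inverting $g$},
\end{equation}
whenever $\Phi$ comes from a spherical map. The same formulas hold for the map of Proposition \ref{pr:sections}(4), since they can be checked after restriction to a compositum of $F$ and $\bar k$.

\begin{lemma}\label{lem:p}
Let $F$ have characteristic $p>0$, and let $\Phi$ be one of the maps \eqref{eq:PhiK} with $\Lambda=\Z$. Then \eqref{eq:ss} degenerates, and $K_n(F)$ has no $p$-torsion. The map $\Phi$ restricts to an isomorphism $\bigoplus_w\Hh^{2w-n}(F;\Z(w))\to K_n(F)$ that splits the filtration.
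\end{lemma}
\begin{proof}
By Geisser--Levine \cite{GL} and Izhboldin \cite{Izhboldin}, the group $\Hh^j(F;\Z(w))$ is uniquely $p$-divisible for $j<w$ and has no $p$-torsion for $j=w$. The differentials in \eqref{eq:ss} vanish after inverting $p$, so they vanish. Consequently no quotient $K_n(F)/\Fil^w$ has $p$-torsion. Thus $K_n(F)$ is a subgroup of $K_n(F)[1/p]$, and
\[ \Fil^w=K_n(F)\cap\Fil^w[1/p]. \]
It is now enough to show that $\Phi$ takes each $\Hh^{2w-n}(F;\Z(w))$ into $K_n(F)$. Indeed, the restricted map will then respect the filtrations and induce the identity on each layer.

For $w=n$ this is clear, since $\Phi$ is the identity of $\Fil^n[1/p]=\KM_n(F)[1/p]$. Let $w<n$, and put $T=K_n(F)[1/p]/K_n(F)$. This is a $p$-primary torsion group. It is a quotient of $\KM_n(F)[1/p]$, because $K_n(F)/\Fil^n$ is $p$-divisible. Choose $g>1$ prime to $p$. By \eqref{eq:eigen}, $\psi^g$ acts on $T$ as $g^n$, and it acts as $g^w$ on the image of $\Hh^{2w-n}(F;\Z(w))$ in $T$. This image is therefore killed by $g^n-g^w$. It is also $p$-primary and $p$-divisible, so it is $0$.
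\end{proof}

The two theorems on $K$-theory follow.

\thmSplit*
\begin{proof}
Take $E=\kgl$ in Propositions \ref{pr:sections}(1) and \ref{pr:Phi}. This proves the theorem in characteristic $0$. In positive characteristic, apply Lemma \ref{lem:p} as well.
\end{proof}

\thmChern*
\begin{proof}
In characteristic $0$, take the map \eqref{eq:PhiK} given by Proposition \ref{pr:sections}(3) in situation (a), and the one given by Proposition \ref{pr:sections}(2) in situation (b). In positive characteristic, take the map of Proposition \ref{pr:sections}(4), restrict it as in Lemma \ref{lem:p}, and tensor with $\Lambda$. In each case we obtain a natural isomorphism of graded rings. By \eqref{eq:eigen}, its inverse is rationally the Chern character.
\end{proof}

For a smooth variety $X$, let $\mathcal K_n$ and $\mathcal H^j(\Z(w))$ be the Zariski sheaves on $X$ associated with $K$-theory and with motivic cohomology.

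\begin{corollary}\label{cor:sheaves}
Let $X$ be a smooth variety over an algebraically closed field. There is an isomorphism of sheaves of graded rings
\[ \mathcal K_*\cong\bigoplus_w\mathcal H^{2w-*}(\Z(w)). \]
\end{corollary}
\begin{proof}
We may assume that $X$ is connected, with function field $F$. By the Gersten resolutions, each side is the subsheaf of its generic stalk defined by the vanishing of residues along divisors. It is therefore enough to show that $\Phi$ commutes with residues.

Let $F'$ be the function field of a prime divisor. After the choice of a uniformizer, there is a residue map $\partial:\pi_{s,w}(E;F)\to\pi_{s+1,w+1}(E;F')$ that is natural in the motivic spectrum $E$. So with $c$ inverted, $\partial\sigma-\sigma\partial$ takes values in $B_{s+1,w+1}(F')$, and it vanishes by \eqref{eq:rigid}. Hence $\partial\Phi=\Phi\partial$ after inverting $c$. In characteristic $p$ the $K$-groups of $F'$ have no $p$-torsion, so the identity holds integrally.
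\end{proof}

\appendix

\section{Extensions by groups of finite exponent}\label{sec:appendix}

A subgroup $B$ of an abelian group $M$ is \emph{pure} if $B/n\to M/n$ is injective for all $n\ge1$. It is enough to check this for prime powers $n$. We call a short exact sequence pure if its first term is pure in its second. Pure exact sequences are preserved by filtered colimits and by pushouts. The following fact is classical \cite[Thm.~7]{Kaplansky}.

\begin{lemma}\label{lem:pure}
A pure subgroup of finite exponent is a direct summand.
\end{lemma}

For a classical spectrum $X$, put $\hat\pi_sX=\prod_\ell\lim_\nu\pi_s(X/\ell^\nu)$, where $\ell$ now runs over all primes.

\begin{proposition}\label{pr:fracture}
Let $C\to X\to Y$ be a fibre sequence of spectra. Suppose that each $\pi_sC$ has finite exponent, and that $\pi_s(X/q)\to\pi_s(Y/q)$ is surjective for all $s$ and all prime powers $q$. Then the following hold for every $s$.
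\begin{enumerate}
\item The sequence $0\to\pi_sC\to\pi_sX\to\pi_sY\to0$ is split exact.
\item The map $\pi_sX\to\pi_sY\times_{\hat\pi_sY}\hat\pi_sX$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
By the surjectivity hypothesis, $\pi_s(C/q)\to\pi_s(X/q)$ is injective for all $s$. The group $(\pi_sC)/q$ is a subgroup of $\pi_s(C/q)$, so $(\pi_sC)/q\to(\pi_sX)/q$ is injective too. An element of the kernel of $\pi_sC\to\pi_sX$ is therefore divisible in $\pi_sC$ by every prime power. It is $0$, because $\pi_sC$ has finite exponent. Since this holds for all $s$, the sequence in (1) is exact. We have just seen that it is pure, so it splits by Lemma \ref{lem:pure}.

For (2), consider the exact sequences
\[ 0\to(\pi_sC)/\ell^\nu\to\pi_s(C/\ell^\nu)\to(\pi_{s-1}C)[\ell^\nu]\to0. \]
As $\nu$ grows, the groups on the left stabilize at the $\ell$-primary part of $\pi_sC$. The transition maps on the right are multiplication by $\ell$, so that tower has limit $0$. Hence $\pi_sC\to\hat\pi_sC$ is an isomorphism. Now map the sequence in (1) to the exact sequence $0\to\hat\pi_sC\to\hat\pi_sX\to\hat\pi_sY$. A diagram chase gives (2).
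\end{proof}

\end{document}
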